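\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathtools}

\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\E{\mathbb{E}}
\newcommand\pE{\widetilde{\mathbb{E}}}
\newcommand\eps{\varepsilon}
\newcommand\reg{\mathrm{reg}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Estimating the matrix $p\to q$ norm with multilinear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the $4/3\to4$ norm of an $m\times n$ matrix can be approximated in polynomial time within a factor $O((mn)^\eps)$, for every fixed $\eps>0$. The previous exponent for square matrices was $1/6$. As a consequence, the worst approximation exponent over all $p\to q$ norms drops from the value $3-2\sqrt2$ of Guth, Maldague and Urschel to $1/8+\eps$. For the $2\to q$ norm, with $q$ between consecutive even integers $q_0$ and $q_1$, we obtain the exponent $(q-q_0)(q_1-q)/(2q^2)+\eps$. If no inner product between distinct rows is much larger than the typical one, we halve this exponent. The halved exponent matches a lower bound against low-degree polynomials for every real $q>2$.
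\end{abstract}

\maketitle

\section{Introduction}

For $A\in\C^{m\times n}$ and $1\le p,q\le\infty$, let
$$\|A\|_{p\to q}=\max_{x\ne0}\frac{\|Ax\|_q}{\|x\|_p}.$$
We ask how accurately this number can be estimated in polynomial time. Our main interest is the range $p\le2\le q$. It contains the Hausdorff--Young and Fourier restriction inequalities, and it is connected to large value problems \cite{Guth}, small-set expansion and quantum separability \cite{BBH}.

Write $p^*$ for the exponent conjugate to $p$, so that $\|A\|_{p\to q}=\|A^*\|_{q^*\to p^*}$. The norm is easy to compute if $p=1$, $q=\infty$ or $p=q=2$, and it can be approximated within a constant factor if $q\le2\le p$ \cite{Nes}. Throughout, $p$, $q$ and $\eps>0$ are fixed, the constants in $O(\cdot)$ and $\lesssim$ may depend on them, and inputs have rational real and imaginary parts. An \emph{$\alpha$-approximation} is a deterministic polynomial time algorithm that returns a number between $\|A\|_{p\to q}$ and $\alpha\|A\|_{p\to q}$.

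\subsection{Hardness Results}
Under complexity assumptions, a factor $2^{\log^{1-\eps}n}$ cannot be achieved when $2<q\le p<\infty$ \cite{BV} or $2<p<q<\infty$ \cite{BGG}. Barak et al.\ \cite{BBH} proved a weaker conditional bound for the $2\to4$ norm. None of these bounds reaches a fixed power of the dimension. Evidence for polynomial factors comes from planted problems. Mao and Wein \cite{MW} determined when low-degree polynomials fail to detect a sparse vector in a random subspace, and Guth \cite{Guth} explains what this means for large value estimates.

\subsection{Existing Algorithms}
By interpolating between the easy cases, Steinberg \cite{Ste} obtained an $O(m^{(q-2)/q^2})$-approximation for $p,q\ge2$, and the factor $O(\max\{m,n\}^{25/128})$ for all $p$ and $q$. Guth, Maldague and Urschel \cite{GMU} used the rows of $A$ as test vectors. This gives the factor $O(m^{(q-2)/(2q(q-1))})$ for the $2\to q$ norm and lowers the worst exponent to $3-2\sqrt2$. For even $q$, Hopkins and Tiegel \cite{HT} achieved the factor $n^{1/4-1/(2q)}$ for the $2\to q$ norm, and asked whether $n^\eps$ is possible. Their extension to $p\ne2$ loses a further factor $n^{|1/p-1/2|}$. For random matrices, Diakonikolas, Hopkins, Pensia and Tiegel \cite{DHPT} gave sum-of-squares certificates that nearly reach the threshold of \cite{MW}.

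\subsection{Our Results}
For $2\le q<\infty$, put $q_0=2\lfloor q/2\rfloor$, $q_1=q_0+2$, and
$$\gamma(q)=\frac{(q-q_0)(q_1-q)}{2q^2},\qquad
\phi(q)=\begin{cases}\gamma(q),&2\le q\le4,\\ (q-4)/q^2,&q\ge4.\end{cases}$$
We set $\phi(\infty)=0$. Both functions have maximum $1/16$. We begin with $p=2$.

\begin{theorem}\label{thm:2q}
For $2\le q<\infty$ and $\eps>0$, the $2\to q$ norm has an $O(m^{\gamma(q)+\eps})$-approximation.
\end{theorem}

The exponent $\gamma(q)$ is smaller than that of \cite{GMU} for every $q>2$. Our main result allows both spaces to be non-Euclidean.

\begin{theorem}\label{thm:pq}
For $1\le p\le2\le q\le\infty$ and $\eps>0$, the $p\to q$ norm has an
$$O\big(m^{\phi(q)}\,n^{\phi(p^*)}\,(mn)^\eps\big)\text{-approximation}.$$
In particular, the $4/3\to4$ norm has an $O((mn)^\eps)$-approximation. For all $1\le p,q\le\infty$, the $p\to q$ norm has an $O(\max\{m,n\}^{1/8+\eps})$-approximation.
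\end{theorem}

For a natural class of matrices we can do better. Given $\mu\ge1$, call a matrix \emph{$\mu$-flat} if no entry exceeds $\mu$ times the root mean square of the entries in absolute value. For example, every $\pm1$ matrix is $1$-flat.

\begin{theorem}\label{thm:flat}
Let $2\le q<\infty$ and $\eps>0$.
\begin{itemize}
\item[(a)] On matrices $A\in\R^{m\times n}$ for which the off-diagonal part of $AA^T$ is $\mu$-flat, the $2\to q$ norm has an $O(\mu\,m^{\gamma(q)/2}(mn)^\eps)$-approximation.
\item[(b)] On $\mu$-flat matrices $A\in\R^{n\times n}$, the $q^*\to q$ norm has an $O(\mu\,n^{\phi(q)+\eps})$-approximation.
\end{itemize}
\end{theorem}

In \S\ref{sec:examples} we show that low-degree polynomials cannot beat the exponent in (a) for any $q$, nor the exponent in (b) for any $q\le4$. Table \ref{tab} gives some values. We have not been able to remove the flatness hypothesis, so for arbitrary matrices our exponent in these cases is twice the lower bound.

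\begin{table}[t]
\centering
\begin{tabular}{|l||c|c|c|c|}
\hline
norm & \cite{GMU} & all matrices & flat case & low-degree bound\\
\hline\hline
$2\to3$ & $1/12$ & $1/18$ & $1/36$ & $1/36$\\
$2\to4$ & $1/12$ & $0$ & $0$ & $0$\\
$2\to5$ & $3/40$ & $1/50$ & $1/100$ & $1/100$\\
$4/3\to4$ & $1/6$ & $0$ & $0$ & $0$\\
$\sqrt2\to2+\sqrt2$ & $0.1716$ & $0.0711$ & $0.0355$ & $0.0355$\\
$8/5\to8/3$ & $3/20$ & $1/8$ & $1/16$ & $1/16$\\
\hline
worst $p\to q$ & $3-2\sqrt2$ & $1/8$ & & $1/16$\\
\hline
\end{tabular}
\vspace{3mm}
\caption{Exponents of $\max\{m,n\}$ in the approximation factor, with $\eps$ omitted. The last three columns come from Theorems \ref{thm:2q} and \ref{thm:pq}, Theorem \ref{thm:flat}, and \S\ref{sec:examples}.}
\label{tab}
\end{table}

All three theorems rest on Lemma \ref{lem:key}. It says that a sum-of-squares relaxation of constant degree nearly computes the norm of a multilinear form on Euclidean spaces, provided that this norm is multiplicative under tensor powers. We then encode each matrix problem in a suitable form. Several ingredients are standard: pseudo-expectations \cite{BBH,BKS}, the multiplicativity of $p\to q$ norms for $p\le q$ \cite{Bec}, and the device of testing a tensor square on identity matrices, known from quantum information theory \cite{HW}.

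Section \ref{sec:2q} contains the lemma, the results on the $2\to q$ norm, and the examples. Section \ref{sec:pq} treats $p<2$.

\section{Estimating the $2\to q$ Norm}\label{sec:2q}

From now on all matrices and vectors are real. This costs only a constant factor. Indeed, the norm of a complex matrix lies between the maximum and the sum of the norms of its real and imaginary parts, and the real and complex norms of a real matrix differ by a factor of at most $2$. In particular, the Riesz--Thorin theorem holds with a factor $2$. We also use the following consequence of Minkowski's inequality \cite{Bec}:
\begin{equation}\label{eq:mult}
\|A^{\otimes k}\|_{p\to q}=\|A\|_{p\to q}^k\qquad\text{for }p\le q.
\end{equation}

Let $T$ be an $r$-linear form on Euclidean spaces $V_1,\dots,V_r$ of dimensions $d_1,\dots,d_r$. Let $\|T\|$ be its maximum on unit vectors, and let $\|T\|_F$ be the Euclidean norm of its coefficients in orthonormal bases. We regard $T^{\otimes k}$ as an $r$-linear form on $V_1^{\otimes k},\dots,V_r^{\otimes k}$, and define
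$$\|T\|_\reg=\sup_{k\ge1}\|T^{\otimes k}\|^{1/k}.$$
The identity tensor $\sum_ie_i\otimes e_i\in V_c^{\otimes2}$ has norm $\sqrt{d_c}$, and the value of $T^{\otimes2}$ on these $r$ tensors is $\|T\|_F^2$. Hence
\begin{equation}\label{eq:frob}
\|T\|_F\le\|T\|_\reg\,(d_1\cdots d_r)^{1/4}.
\end{equation}

\begin{lemma}\label{lem:key}
Fix $r\ge2$ and $\eps>0$. There is a deterministic polynomial time algorithm which, given an $r$-linear form $T$ on $\R^{d_1},\dots,\R^{d_r}$ with all $d_c\le d$, returns a number $Z$ such that
$$\|T\|\le Z\le C_{r,\eps}\,d^{\eps}\,\|T\|_\reg.$$
\end{lemma}

\begin{proof}
A \emph{pseudo-expectation} of degree $D$ is a linear functional $\pE$ on the real polynomials of degree at most $D$ such that $\pE1=1$ and $\pE f^2\ge0$ whenever $\deg f\le D/2$. It satisfies the Cauchy--Schwarz inequality. Fix a power of two $t\ge r$. Repeated use of Cauchy--Schwarz, after padding with factors equal to $1$, gives
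\begin{equation}\label{eq:holder}
|\pE f_1\cdots f_j|\le\prod_{i=1}^j\big(\pE f_i^t\big)^{1/t}\qquad\text{for }j\le t\text{ and }\deg f_i\le D/t.
\end{equation}

Let $u$ be a polynomial map with values in a Euclidean space $V$, and let $P_W$ denote the orthogonal projection onto a subspace $W$. For $0\le\theta\le1/2$ define
$$[u]_\theta=\max_{0\ne W\subseteq V}\left(\frac{\pE\|P_Wu\|_2^2}{(\dim W)^\theta}\right)^{1/2},\qquad
[u]_{\theta,K}=\max_{1\le k\le K}[u^{\otimes k}]_\theta^{1/k}.$$
If $\lambda_1\ge\lambda_2\ge\cdots\ge0$ are the eigenvalues of $\pE uu^T$, then $[u]_\theta^2=\max_j(\lambda_1+\dots+\lambda_j)/j^\theta$. Projecting $u$ increases none of these eigenvalues. Therefore
\begin{equation}\label{eq:mono}
[P_Wu^{\otimes k}]_{\theta,K}\le[u]_{\theta,kK}^k\qquad\text{for all }W\subseteq V^{\otimes k}.
\end{equation}

Fix $\delta>0$ such that $1/(2\delta)$ is an integer and $r\delta\le\eps$. For $\theta,\theta_1,\dots,\theta_r\in[0,1/2]$ with each $\theta_c\in\{\theta,\theta+\delta\}$, let $H(\theta;\theta_1,\dots,\theta_r)$ be the following statement.

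\smallskip
\noindent\emph{For every $\eta>0$ there are positive integers $C,K,D$ such that
\begin{equation}\label{eq:H}
|\pE\,S(u_1,\dots,u_r)|\le C\,d^{\eta}\,\|S\|_F^{2\theta}\prod_{c=1}^rd_c^{(\delta+\theta_c-\theta)/2}\,[u_c]_{\theta_c,K}
\end{equation}
for all $b,d\ge1$, all $r$-linear forms $S$ with $\|S\|_\reg\le1$ on Euclidean spaces $V_c$ of dimensions $1\le d_c\le d$, all $V_c$-valued polynomial maps $u_c$ of degree at most $b$, and all pseudo-expectations of degree at least $Db$.}
\smallskip

\noindent Here $0^0=1$. We prove the statement when all parameters equal $1/2$, and then lower them one at a time to $0$.

\smallskip
\emph{Step 1: $H(\frac12;\frac12,\dots,\frac12)$ holds.}
We have $|\pE S(u_1,\dots,u_r)|\le\|S\|_F\|\pE\,u_1\otimes\dots\otimes u_r\|_2$. Let $u_c'$ be a copy of $u_c$ in new variables. The product functional $\pE\otimes\pE$ is a pseudo-expectation, since its moment matrix is a principal submatrix of the tensor square of that of $\pE$. By \eqref{eq:holder},
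$$\|\pE\,u_1\otimes\dots\otimes u_r\|_2^2=(\pE\otimes\pE)\prod_c\langle u_c,u_c'\rangle\le\prod_c\Big((\pE\otimes\pE)\langle u_c,u_c'\rangle^t\Big)^{1/t}.$$
Put $v=u_c^{\otimes t/2}$. The $j$th eigenvalue of $\pE vv^T$ is at most $[v]_{1/2}^2/\sqrt j$, so
$$(\pE\otimes\pE)\langle u_c,u_c'\rangle^t=\|\pE vv^T\|_F^2\le(1+t\log d)\,[u_c]_{1/2,t}^{2t}.$$
This proves \eqref{eq:H} with $K=t$.

\smallskip
\emph{Step 2: with $\theta'=\theta+\delta$, the statement $H(\theta';\theta',\dots,\theta')$ implies $H(\theta;\theta',\dots,\theta')$.}
This holds because $\|S\|_F^{2\delta}\le\prod_cd_c^{\delta/2}$ by \eqref{eq:frob}.

\smallskip
\emph{Step 3: with $\theta'=\theta+\delta$, the statement $H(\theta;\theta',\theta_2,\dots,\theta_r)$ implies $H(\theta;\theta,\theta_2,\dots,\theta_r)$.}
Given $\eta$, take $C$ and $K$ from the hypothesis. Choose $L$ with $r2^{-L}\le\eta$, and put $K'=tK^L$. All polynomials below have degree at most a constant times $b$. So the argument is valid once the degree of $\pE$ is a large enough constant times $b$.

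Write $S(v_1,\dots,v_r)=\langle v_1,M(v_2\otimes\dots\otimes v_r)\rangle$ with $M$ linear. Take an orthonormal eigenbasis of $MM^T$, ordered by decreasing eigenvalue. For a power of two $h\le d_1$, let $U\subseteq V_1$ be spanned by the eigenvectors with index in $[h,2h)$. Then
$$\dim U\le h,\qquad\|P_UM\|_{2\to2}\le\sigma:=\|S\|_F/\sqrt h.$$
Consider the $U$-valued polynomial map $\xi=P_UM(u_2\otimes\dots\otimes u_r)$, and put
$$a_l=[\xi]_{\theta',K^l},\qquad R=\sigma^{2\theta}\prod_{c\ge2}d_c^{(\delta+\theta_c-\theta)/2}\,[u_c]_{\theta_c,K'}.$$
We claim that
\begin{equation}\label{eq:rec}
a_l^2\le Cd^\eta R\,a_{l+1}\quad(0\le l<L),\qquad\qquad a_L\le d^{r/2}R.
\end{equation}

For the first claim, let $k\le K^l$, and let $W\subseteq U^{\otimes k}$ have dimension $w\ge1$. Let $S'$ be the restriction of $S^{\otimes k}$ to $W,V_2^{\otimes k},\dots,V_r^{\otimes k}$. These spaces have dimension at most $d^k$, and
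$$\|S'\|_\reg\le1,\qquad\|S'\|_F^2=\|P_W(P_UM)^{\otimes k}\|_F^2\le\sigma^{2k}w.$$
Moreover,
$$S'(P_W\xi^{\otimes k},u_2^{\otimes k},\dots,u_r^{\otimes k})=\|P_W\xi^{\otimes k}\|_2^2.$$
We apply the hypothesis to $S'$ and these maps. The dimension $w$ appears in \eqref{eq:H} with exponent $(\delta+\theta'-\theta)/2=\delta$, and the Frobenius norm contributes a further factor $w^\theta$. Together with \eqref{eq:mono}, this gives
$$\pE\|P_W\xi^{\otimes k}\|_2^2\le C\,d^{k\eta}\,w^{\theta'}(R\,a_{l+1})^k.$$
The first claim follows on dividing by $w^{\theta'}$, taking $k$th roots, and maximizing over $W$ and $k$.

For the second claim, let $k\le K^L$. Since $(P_UM)^{\otimes k}$ has norm at most $\sigma^k$, the polynomial $\sigma^{2k}\prod_{c\ge2}\|u_c\|_2^{2k}-\|\xi\|_2^{2k}$ is a sum of squares. By \eqref{eq:holder} and $\theta_c\le1/2$,
$$[\xi^{\otimes k}]_{\theta'}^2\le\pE\|\xi\|_2^{2k}\le\sigma^{2k}\prod_{c\ge2}\big(\pE\|u_c^{\otimes kt}\|_2^2\big)^{1/t}\le\sigma^{2k}\prod_{c\ge2}d^{k/2}[u_c]_{\theta_c,K'}^{2k}.$$
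Thus $a_L\le\sigma^{1-2\theta}d^{r/4}R$. As $\sigma\le d^{r/4}$ by \eqref{eq:frob}, the second claim follows.

Iterating \eqref{eq:rec} gives
$$a_0\le(Cd^\eta R)^{1-2^{-L}}a_L^{2^{-L}}\le Cd^{2\eta}R.$$
By Cauchy--Schwarz,
$$|\pE\langle u_1,\xi\rangle|\le\big(\pE\|P_Uu_1\|_2^2\big)^{1/2}\big(\pE\|\xi\|_2^2\big)^{1/2}\le h^{\theta+\delta/2}\,[u_1]_\theta\,Cd^{2\eta}R.$$
Now $h^\theta\sigma^{2\theta}=\|S\|_F^{2\theta}$ and $h^{\delta/2}\le d_1^{\delta/2}$. Also, $S(u_1,\dots,u_r)$ is the sum of $\langle u_1,\xi\rangle$ over at most $1+\log_2d$ values of $h$. We obtain \eqref{eq:H} with $\theta_1=\theta$, with $3\eta$ and $K'$ in place of $\eta$ and $K$, and with a larger constant. Since $\eta$ was arbitrary, Step 3 is complete.

\smallskip
\emph{Step 4: the algorithm.}
By symmetry, Step 3 applies to each of the $r$ arguments. One use of Step 2 and $r$ uses of Step 3 lower all the parameters by $\delta$. Hence $H(0;0,\dots,0)$ holds. Take its constants for $\eta=\eps/2$, and enlarge $D$ so that it is even and at least $\max\{2K,r\}$.

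Let $x=(x_1,\dots,x_r)$ be variables, with $x_c\in\R^{d_c}$. Let $Z_0$ be the maximum of $\pE\,T(x_1,\dots,x_r)$ over the pseudo-expectations of degree $D$ that satisfy $\pE\|x\|_2^{2k}\le r^k$ for $1\le k\le D/2$. Evaluation at unit vectors is feasible, so $Z_0\ge\|T\|$. Every feasible $\pE$ has $[x_c]_{0,K}\le\sqrt r$. If $T\ne0$, then \eqref{eq:H} applied to $S=T/\|T\|_\reg$ gives
$$Z_0\le C\,r^{r/2}\,d^{\eps/2+r\delta/2}\,\|T\|_\reg\le C\,r^{r/2}\,d^\eps\,\|T\|_\reg.$$
The number $Z_0$ is the value of a semidefinite program of size $d^{O(D)}$. All feasible moments are at most $r^{D/2}$ in absolute value, and the feasible region contains a ball of radius $(2d)^{-O(D)}$ around the moments of the uniform measure on the cube $\|x\|_\infty\le1/(2d)$. So the ellipsoid method \cite{GLS} finds in polynomial time an upper bound $Z$ on $Z_0$ whose error is at most the largest absolute value of a coefficient of $T$. This error is at most $\|T\|$.
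\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2q}]
We may assume $n\le m$. Indeed, Gaussian elimination gives $AA^T=B\Lambda B^T$ with $B$ square and $\Lambda\ge0$ diagonal. Choose a rational diagonal matrix $\Sigma$ with $\Lambda\le\Sigma^2\le4\Lambda$. Since $\|A\|_{2\to q}^2$ is the maximum of $w^TAA^Tw$ over $\|w\|_{q^*}=1$, replacing $A$ by $B\Sigma$ changes the norm by a factor of at most $2$.

If $q$ is even, let $T(x_1,\dots,x_q)=\sum_i\prod_c(Ax_c)_i$. By H\"older's inequality, $\|T\|=\|A\|_{2\to q}^q$. The form $T^{\otimes k}$ arises from $A^{\otimes k}$ in the same way, so $\|T\|_\reg=\|T\|$ by \eqref{eq:mult}. Lemma \ref{lem:key} gives an $O(n^\eps)$-approximation.

For general $q$, let $\vartheta=q_0(q_1-q)/(2q)$, so that $1/q=\vartheta/q_0+(1-\vartheta)/q_1$. The Riesz--Thorin theorem and H\"older's inequality give
$$\|A\|_{2\to q}\lesssim\|A\|_{2\to q_0}^{\vartheta}\|A\|_{2\to q_1}^{1-\vartheta}\le m^{\vartheta(1/q_0-1/q)}\|A\|_{2\to q}=m^{\gamma(q)}\|A\|_{2\to q}.$$
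We approximate the two norms in the second expression by the even case.
\end{proof}

The loss in this proof is largest when the $2\to q_1$ norm is attained by a single row, and so reveals nothing about vectors that correlate with many rows. To remove this effect we delete the diagonal of the Gram matrix.

We first record that an $m\times m$ matrix $B$ which is $\mu$-flat satisfies
\begin{equation}\label{eq:flat}
\|B\|_{1\to\infty}\le\mu\,m^{-1/q}\,\|B\|_{q^*\to q}\qquad\text{for }q\ge2.
\end{equation}
Indeed, some column has at least the average $\ell_2$ norm, and its $\ell_q$ norm is then at least $m^{1/q}$ times the root mean square entry of $B$.

\begin{proof}[Proof of Theorem \ref{thm:flat}(a)]
By Theorem \ref{thm:2q} we may assume $q_0<q<q_1$. Put $\lambda=\|A\|_{2\to q}$ and $\rho=\|A\|_{2\to\infty}\le\lambda$. Let $G$ be $AA^T$ with its diagonal set to zero. Then $\|G\|_{q^*\to q}\le\lambda^2+\rho^2\le2\lambda^2$. Put $k=q_0/2$, and define $s$ by $1/s^*=1/2+k/q$. Then $q/s=(q-q_0)/2\in(0,1)$. By Riesz--Thorin and \eqref{eq:flat},
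$$\|G\|_{s^*\to s}\lesssim\|G\|_{q^*\to q}^{q/s}\|G\|_{1\to\infty}^{1-q/s}\lesssim\mu\,m^{-(q_1-q)/(2q)}\lambda^2.$$

Write $\circ$ for the entrywise product. For $z,z'\in\R^m$ and $x_c,x_c'\in\R^n$, define the $q_1$-linear form
$$T=\big\langle z\circ Ax_1\circ\dots\circ Ax_k,\;G\,(z'\circ Ax_1'\circ\dots\circ Ax_k')\big\rangle.$$
On unit vectors, both entrywise products have $\ell_{s^*}$ norm at most $\lambda^k$. The form $T^{\otimes j}$ is built in the same way from $A^{\otimes j}$ and $G^{\otimes j}$. So \eqref{eq:mult} gives $\|T\|_\reg\le\lambda^{q_0}\|G\|_{s^*\to s}$. By Lemma \ref{lem:key} and Theorem \ref{thm:2q}, we can compute numbers $Y$ and $Z$ with
\begin{align*}
\|A\|_{2\to q_0}^{q_0}\le Y&\lesssim(mn)^\eps\,m^{(q-q_0)/q}\,\lambda^{q_0},\\
\|T\|\le Z&\lesssim\mu\,(mn)^\eps\,m^{-(q_1-q)/(2q)}\,\lambda^{q_1}.
\end{align*}
Set $Q=\max\{\rho^q,\,Y^{(q_1-q)/2}Z^{(q-q_0)/2}\}$. The bounds above give
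$$Q\lesssim\mu\,(mn)^\eps\,m^{(q-q_0)(q_1-q)/(4q)}\lambda^q=\mu\,(mn)^\eps\big(m^{\gamma(q)/2}\lambda\big)^q.$$
It remains to show that $\lambda^q\lesssim Q\log(2m)$. We may then output a constant multiple of $(Q\log(2m))^{1/q}$.

Assume $\lambda>0$. Take a unit vector $x$ such that $y=Ax$ has $\|y\|_q=\lambda$. The entries with $|y_i|<\lambda(2m)^{-1/q}$ contribute at most $\lambda^q/2$ to $\|y\|_q^q$, and the others lie in $O(\log(2m))$ dyadic ranges. So there are $\tau>0$ and a set $I$ of rows with $|y_i|\ge\tau$ on $I$ and $\lambda^q\lesssim|I|\tau^q\log(2m)$. We show that $|I|\tau^q\le2Q$.

If $|I|\tau^2\le2\rho^2$, this follows from $\tau\le\rho$. Otherwise, let $w$ equal $\sgn(y)$ on $I$ and $0$ elsewhere. Since $\|A^Tw\|_2\ge\langle w,y\rangle\ge|I|\tau$, we have
$$\langle w,Gw\rangle\ge|I|^2\tau^2-|I|\rho^2\ge|I|^2\tau^2/2.$$
Evaluate $T$ at $x_c=x_c'=x$ and $z=z'$, where $z_i=w_i/y_i^k$ on $I$ and $z_i=0$ elsewhere. The value is $\langle w,Gw\rangle$, and $\|z\|_2^2\le|I|\tau^{-q_0}$. Hence $|I|\tau^{q_1}\le2Z$. Since also $|I|\tau^{q_0}\le Y$, we conclude that
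\[|I|\tau^q=(|I|\tau^{q_0})^{(q_1-q)/2}(|I|\tau^{q_1})^{(q-q_0)/2}\le2Q.\qedhere\]
\end{proof}

\subsection{Examples}\label{sec:examples}
We now give two distributions on matrices whose norms differ by nearly the factor in Theorem \ref{thm:flat}, and which low-degree polynomials cannot tell apart. This is a standard form of evidence for computational hardness, but it is not a lower bound for all algorithms. The moment matching construction is due to Diakonikolas, Kane and Stewart \cite{DKS}, and the Hermite calculation follows \cite{MW}; see also \cite{DHPT}. We only choose the parameters.

\begin{proposition}\label{prop:low}
Suppose that $q>2$ is not an even integer, and let $0<\kappa<\gamma(q)/2$. There are distributions $\mathbb P_0$ and $\mathbb P_1$ on $\R^{m\times n}$, where $n=\lceil m^{2/q}\rceil$, with the following properties as $m\to\infty$.
\begin{itemize}
\item[(i)] With probability $1-o(1)$, we have $\|A\|_{2\to q}\lesssim m^{1/q}$ under $\mathbb P_0$, and $\|A\|_{2\to q}\gtrsim m^{1/q+\kappa}$ under $\mathbb P_1$.
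\item[(ii)] Under both distributions, the off-diagonal part $G$ of $AA^T$ is $O(\sqrt{\log m})$-flat with probability $1-o(1)$.
\item[(iii)] If $D=m^{o(1)}$, then every polynomial $f$ of degree at most $D$ in the entries of $A$ satisfies $|\E_1f-\E_0f|\le o(1)\sqrt{\operatorname{Var}_0f}$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $b=m^{\kappa q/(q-q_0)}$. The bound on $\kappa$ means that, for some $c>0$,
\begin{equation}\label{eq:b}
b^4=m^{q_1/q-1-c}\le m^{-c}n.
\end{equation}
Let $\varphi$ be the standard Gaussian density, and let $\omega=c_0b^{-q_0}$ for a small constant $c_0=c_0(q)>0$. There is a unique even polynomial $\psi$ of degree at most $q_0$ with $\int_{-1}^1\psi(t)t^j\,dt=-\omega b^j$ for $j=0,2,\dots,q_0$. Its coefficients are $O(c_0)$, so we may assume $|\psi|\le\varphi$ on $[-1,1]$. Let $\nu$ have density $\varphi+\psi\mathbf 1_{[-1,1]}$, together with atoms of mass $\omega/2$ at $\pm b$. Then $\nu$ is a symmetric probability measure whose moments of order less than $q_1$ are Gaussian.

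Under $\mathbb P_0$, the entries of $A$ are independent standard Gaussians. Under $\mathbb P_1$, choose $x$ uniformly from $\{\pm n^{-1/2}\}^n$ and let the rows be $a_i=\xi_ix+g_i$. Here $\xi_i\sim\nu$, the vector $g_i$ is standard Gaussian in $x^\perp$, and all are independent given $x$. The same description with Gaussian $\xi_i$ gives $\mathbb P_0$.

(i) Under $\mathbb P_0$, Chevet's inequality and Gaussian concentration \cite{Ver} give $\|A\|_{2\to q}\lesssim m^{1/q}+\sqrt n$ with probability $1-o(1)$. By \eqref{eq:b}, we have $\omega m\gtrsim\sqrt m$. So under $\mathbb P_1$, with probability $1-o(1)$, at least $\omega m/2$ entries of $Ax$ equal $\pm b$. Then $\|Ax\|_q^q\gtrsim mb^{q-q_0}=m^{1+\kappa q}$.

(ii) With probability $1-o(1)$, all $|\xi_i|$ are at most $b\le n^{1/4}$, all $\|a_i\|_2^2$ lie in $[n/2,2n]$, and $|\langle a_i,a_j\rangle|\lesssim\sqrt{n\log m}$ for all $i\ne j$. As $AA^T$ has rank at most $n$,
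$$\|G\|_F^2\ge(\tr AA^T)^2/n-4mn^2\gtrsim m^2n.$$
So the root mean square entry of $G$ is $\gtrsim\sqrt n$.

(iii) Let $H_j$ be the orthonormal Hermite polynomials, and put $h_j=\int H_j\,d\nu$. Then $h_j=0$ for $1\le j<q_1$. For $j\le D\le b^2$ and a standard Gaussian $g$, we have $|H_j(b)|\le\E|b+ig|^j\le(2b)^j$. Also $\int_{-1}^1|\psi H_j|\le1$. Hence $|h_j|\le2^{j+1}b^{j-q_0}$ for $q_1\le j\le D$.

Given $x$, the product Hermite polynomial $H_\alpha(a_i)$ has mean $h_{|\alpha|}(|\alpha|!/\alpha!)^{1/2}x^\alpha$. Let $x'$ be an independent copy of $x$, so that $|\E\langle x,x'\rangle^l|\le(D/n)^{l/2}$ for $l\le D$. The sum of $(\E_1H)^2$ over the nonconstant product Hermite polynomials $H$ of degree at most $D$ in the entries of $A$ is therefore
$$\sum_{1\le j_1+\dots+j_m\le D}\E\langle x,x'\rangle^{j_1+\dots+j_m}\prod_ih_{j_i}^2\le\Big(1+\sum_{j=q_1}^Dh_j^2(D/n)^{j/2}\Big)^m-1.$$
By \eqref{eq:b}, the inner sum is dominated by a geometric series with ratio $4b^2\sqrt{D/n}=o(1)$. So it is $O(b^4(D/n)^{q_1/2})\le m^{-1-c+o(1)}$, and the right side is $o(1)$. Expanding $f$ in Hermite polynomials and applying Cauchy--Schwarz proves (iii).
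\end{proof}

Proposition \ref{prop:low} matches the exponent in Theorem \ref{thm:flat}(a). For part (b), take the flat matrix $G$ as the input. Its entries are quadratic in $A$, and $\|G\|_{q^*\to q}$ differs from $\|A\|_{2\to q}^2$ by at most $2n$. So the norms under the two distributions differ by a factor $\gtrsim m^{2\kappa}$. When $2<q<4$, the exponent $2\kappa$ can be taken arbitrarily close to $\phi(q)$.

\section{Improved Matrix $p\to q$ Estimation}\label{sec:pq}

\subsection{From $2\to q$ to $p\to q$}
The $4/3\to4$ norm involves no Euclidean space, so Lemma \ref{lem:key} does not apply directly. We introduce Euclidean variables through diagonal matrices. If $\Delta_z$ is the diagonal matrix with diagonal $z$, then $\|\Delta_z\|_{4\to4/3}\le\|z\|_2$ by H\"older's inequality. We can therefore join many copies of $A$ and $A^T$ in a cycle.

\begin{lemma}\label{lem:cycle}
For every $\eps>0$, the $4/3\to4$ norm has an $O((mn)^\eps)$-approximation.
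\end{lemma}

\begin{proof}
Let $\lambda=\|A\|_{4/3\to4}=\|A^T\|_{4/3\to4}$, and fix an integer $\ell\ge1/\eps$. For $y_j\in\R^m$ and $z_j\in\R^n$, define the $2\ell$-linear form
$$T(y_1,z_1,\dots,y_\ell,z_\ell)=\tr\big(\Delta_{y_1}A\Delta_{z_1}A^T\cdots\Delta_{y_\ell}A\Delta_{z_\ell}A^T\big).$$
On unit vectors, the matrix inside the trace has $4/3\to4/3$ norm at most $\lambda^{2\ell}$. This bounds each of its diagonal entries, so $\|T\|\le m\lambda^{2\ell}$. Each coefficient of $T$ is a product of entries of $A$, so $T^{\otimes k}$ is the corresponding form for $A^{\otimes k}$. By \eqref{eq:mult}, $\|T^{\otimes k}\|\le m^k\lambda^{2\ell k}$. Thus $\|T\|_\reg\le m\lambda^{2\ell}$.

For a lower bound, choose $w$ and $v$ with $\|w\|_{4/3}=\|v\|_{4/3}=1$ and $\langle w,Av\rangle=\lambda$. The entrywise powers $y=|w|^{2/3}$ and $z=|v|^{2/3}$ are Euclidean unit vectors. The matrix $B=\Delta_y^{1/2}A\Delta_z^{1/2}$ satisfies
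$$\big\langle\sgn(w)\circ y,\;B(\sgn(v)\circ z)\big\rangle=\langle w,Av\rangle=\lambda,$$
so $\|B\|_{2\to2}\ge\lambda$. Therefore
$$\|T\|\ge T(y,z,\dots,y,z)=\tr\,(BB^T)^\ell\ge\lambda^{2\ell}.$$
Lemma \ref{lem:key}, with $1$ in place of $\eps$, returns $Z$ with $\lambda^{2\ell}\le Z\lesssim(mn)^2\lambda^{2\ell}$. We output $Z^{1/(2\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pq}]
Write $F(\alpha,\beta)=\|A\|_{p\to q}$, where $\alpha=1/p^*$ and $\beta=1/q$. We can approximate $F$ within a factor $O((mn)^\eps)$ at all nine points of $\{0,\frac14,\frac12\}^2$. If $\alpha=0$ or $\beta=0$, then $F$ is the largest norm of a column or a row. At $(\frac12,\frac12)$ it is the spectral norm. The points $(\frac12,\frac14)$ and $(\frac14,\frac12)$ are covered by Theorem \ref{thm:2q} for $A$ and $A^T$, and the point $(\frac14,\frac14)$ by Lemma \ref{lem:cycle}.

Given $\alpha,\beta\in[0,\frac12]$, round each at random to one of its two neighbours in $\{0,\frac14,\frac12\}$, so that the results $\alpha'$ and $\beta'$ have means $\alpha$ and $\beta$. Then $\E(\beta'-\beta)_+$ equals $4\beta(\frac14-\beta)$ if $\beta\le\frac14$, and $(4\beta-1)(\frac12-\beta)$ otherwise. In both cases it equals $\phi(q)$. Likewise $\E(\alpha'-\alpha)_+=\phi(p^*)$. H\"older's inequality gives
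$$F(\alpha',\beta')\le m^{(\beta'-\beta)_+}\,n^{(\alpha'-\alpha)_+}\,F(\alpha,\beta).$$
Together with the Riesz--Thorin theorem, this shows for $A\ne0$ that
$$F(\alpha,\beta)\lesssim\exp\big(\E\log F(\alpha',\beta')\big)\le m^{\phi(q)}\,n^{\phi(p^*)}\,F(\alpha,\beta).$$
The middle term is an explicit weighted geometric mean of at most four of the nine values. This proves the first assertion.

Since $\phi\le1/16$, we obtain the exponent $1/8+\eps$ whenever $p\le2\le q$. For $p,q\ge2$, Steinberg's exponent $(q-2)/q^2$ is at most $1/8$ \cite{Ste}, and the case $p,q\le2$ follows by duality. For $q\le2\le p$, a constant factor is available \cite{Nes}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}(b)]
Let $\lambda=\|A\|_{q^*\to q}$. Suppose first that $q\le4$. Then $\|A\|_{2\to2}\le n^{1-2/q}\lambda$. By Riesz--Thorin and \eqref{eq:flat},
$$\|A\|_{4/3\to4}\lesssim\lambda^{q/4}\|A\|_{1\to\infty}^{1-q/4}\le\mu\,n^{1/4-1/q}\lambda.$$
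A second use of Riesz--Thorin gives
$$\lambda\lesssim\|A\|_{2\to2}^{4/q-1}\,\|A\|_{4/3\to4}^{2-4/q}\lesssim\mu\,n^{(q-2)(4-q)/(2q^2)}\lambda.$$
If $q\ge4$, then $\|A\|_{4/3\to4}\le n^{1/2-2/q}\lambda$, and Riesz--Thorin and \eqref{eq:flat} give
$$\lambda\lesssim\|A\|_{4/3\to4}^{4/q}\,\|A\|_{1\to\infty}^{1-4/q}\le\mu\,n^{(q-4)/q^2}\lambda.$$
In each case, Lemma \ref{lem:cycle} lets us approximate the middle term within a factor $O(n^\eps)$.
\end{proof}

\subsection{From Theory to Practice}
The degree $D$ in Lemma \ref{lem:key} grows very quickly as $\eps\to0$, so our algorithms are not practical. They also return an estimate of the norm, whereas the algorithms of \cite{GMU,HT} return a test vector as well. Their purpose is to show which exponents can be reached in polynomial time.

Two questions about these exponents remain open. The first is whether the exponent $\gamma(q)/2$ holds for all matrices. Deleting the large off-diagonal entries of $AA^T$ can increase its $q^*\to q$ norm, and this is where the proof of Theorem \ref{thm:flat} stops. The second is whether the factor $(mn)^\eps$ can be achieved whenever $p^*$ and $q$ are both even integers. We have shown this when one of them equals $2$, and when both equal $4$.

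\end{document}
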